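\documentclass[11pt,reqno,british]{article}
\usepackage[utf8]{inputenc}
\usepackage{babel,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}

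\begin{document}

\begin{center}
  \LARGE\bfseries Volume of closed \( G_2 \)-structures\\ with three-torus symmetry
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  A torsion-free \( G_2 \)-structure on a compact manifold locally maximises volume among the closed \( G_2 \)-structures in its cohomology class, and Donaldson has asked whether this maximum is global. We prove that no closed \( G_2 \)-structure with a three-torus symmetry exceeds it. On the seven-torus we also show that every such structure is cohomologous to a flat one. The proof passes to a tri-symplectic four-manifold and fibres it by pseudo-holomorphic tori.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{2020 Mathematics Subject Classification: Primary 53C29; Secondary 53C15, 53D20, 32Q65}}

\section{Introduction}

Hitchin \cite{Hitchin} characterised torsion-free \( G_2 \)-structures on a compact manifold as the critical points of the volume on closed \( G_2 \)-structures in a fixed cohomology class, and showed that they are local maxima. Bryant \cite{Bryant} raised the possibility that the volume is nevertheless unbounded on such a class, which would obstruct convergence of the Laplacian flow. Donaldson \cite[\S1]{Donaldson:743} asks which classes contain closed \( G_2 \)-structures, and whether a critical point is a global maximum. Unboundedness does occur on manifolds without torsion-free structures \cite{Bryant,Mayther}, even in the presence of a three-torus symmetry. The positive results concern special forms of \( \phi \). For products of an associative three-torus with a tri-symplectic four-manifold the bound follows from the inequality of arithmetic and geometric means \cite{Fine-Yao}, \cite[Proposition~2]{Donaldson:743}. For Baraglia's semi-flat structures \cite{Baraglia} the question becomes one about spacelike submanifolds.

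In this paper we answer the maximum question for all competitors with a three-torus symmetry. If \( \hat\phi \) is torsion-free on a compact manifold, and \( \phi\in[\hat\phi] \) is a closed \( G_2 \)-structure preserved by some effective action of \( T^3 \), then
\begin{equation*}
  \Vol(\phi)\leq\Vol(\hat\phi),
\end{equation*}
with equality exactly when \( \phi \) is torsion-free. There is no condition on the orbits, the action need not preserve \( \hat\phi \), and \( \phi \) need not be a deformation of \( \hat\phi \). On \( T^7 \) we also determine the classes that occur. We make no claim about structures with less symmetry. The starting point is the idea of Madsen \cite{Madsen}, and of Madsen and Swann \cite{Madsen-Swann}, that contracting a closed form with the generators of a torus action reduces the geometry to a triple of symplectic forms in dimension four. For closed \( G_2 \)-structures with \( T^3 \) symmetry such reductions have been studied by Yao and Zhou \cite{Yao-Zhou}. In general the triple is accompanied by a closed three-form, and the reduced volume functional is then no longer concave.

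Section~\ref{sec:red} carries out the reduction and expresses the volume in four-dimensional terms. In section~\ref{sec:fib} we show that a tri-symplectic homotopy four-torus is fibred by pseudo-holomorphic tori in every rational direction. Integration along the fibres, in section~\ref{sec:comp}, produces a spacelike surface in \( \bR^{2,3} \) whose area controls the volume; this leads to the main result, Theorem~\ref{thm:main}. We end with three examples, the first of which shows that the theorem contains a sharp determinant inequality of Serre \cite{Serre}.

\section{Reduction via multi-moment forms}
\label{sec:red}

We use the description of \( G_2 \)-geometry in \cite{Bryant}. A three-form \( \phi \) on a seven-manifold \( Y \) is a \( G_2 \)-structure if the quadratic form
\begin{equation*}
  b_\phi(v)=(v\hook\phi)\wedge(v\hook\phi)\wedge\phi
\end{equation*}
is everywhere definite. Equivalently, at each point there is a coframe in which \( \phi \) equals
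\begin{equation}
  \label{eq:model}
  \theta_{123}-\theta_1(e_{13}+e_{42})-\theta_2(e_{14}+e_{23})-\theta_3(e_{12}+e_{34}).
\end{equation}
Here juxtaposition denotes the wedge product. This coframe is orthonormal for the metric of \( \phi \), and \( \det b_\phi \) is a constant multiple of the ninth power of the volume form. We write \( \Vol(\phi) \) for the Riemannian volume. A closed \( G_2 \)-structure is torsion-free precisely when \( \psi={*\phi} \) is closed too.

From now on \( Y \) is compact, connected and without boundary, and \( \phi \) is a closed \( G_2 \)-structure preserved by an effective action of \( T^3 \). Let \( U_1,U_2,U_3 \) be the vector fields given by a basis of the Lie algebra, not necessarily integral, and put
\begin{equation*}
  \alpha_k=\phi(U_i,U_j,\cdot)\quad\text{for \( (ijk) \) cyclic},\qquad c=\phi(U_1,U_2,U_3).
\end{equation*}
Contracting a closed invariant form with a generator gives another closed invariant form. Hence the \( \alpha_k \) are closed and \( c \) is constant. Note that \( \alpha_k(U_l)=c\,\delta_{kl} \). A multi-moment map in the sense of \cite{Madsen-Swann} would be an invariant primitive of \( (\alpha_1,\alpha_2,\alpha_3) \). Compactness rules out a global primitive, so we work with the one-forms themselves.

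\begin{proposition}
  \label{prop:b1}
  The classes \( [\alpha_1],[\alpha_2],[\alpha_3]\in H^1(Y;\bR) \) are linearly independent.
\end{proposition}

\begin{proof}
  A non-trivial linear combination of the \( \alpha_k \) has the form \( \alpha=\phi(U,U',\cdot) \) for independent generators \( U,U' \). We have the pointwise identities
  \begin{equation*}
    (U\hook\phi)\wedge\phi=\pm2U^\flat\wedge\psi,\qquad
    {*\alpha}=\pm U^\flat\wedge U'^\flat\wedge\psi,\qquad
    |\alpha|=|U\wedge U'|.
  \end{equation*}
  By the first, \( U^\flat\wedge\psi \) and \( U'^\flat\wedge\psi \) are closed. Therefore
  \begin{equation*}
    d(U^\flat\wedge U'^\flat\wedge\psi)=U'^\flat\wedge dU^\flat\wedge\psi=U'^\flat\wedge U^\flat\wedge d\psi.
  \end{equation*}
  If \( \alpha=d\nu \), it follows that \( |\Delta\nu|\leq|d\psi|\,|d\nu| \). The strong maximum principle then makes \( \nu \) constant, so \( U\wedge U' \) vanishes identically. This is impossible, since an effective torus action is free on a dense open set.
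\end{proof}

The four-dimensional geometry that appears is the one considered in \cite{Madsen}; it is also known as a hypersymplectic structure \cite{Donaldson:two,Fine-Yao}.

\begin{definition}
  A triple \( \sigma=(\sigma_1,\sigma_2,\sigma_3) \) of two-forms on a four-dimensional vector space is \emph{definite} if it is a basis of a subspace on which the wedge product is definite. A \emph{weakly coherent symplectic triple} on a four-manifold is a triple of closed two-forms that is definite at each point.
\end{definition}

A definite triple has a unique volume form \( \chi \) such that
\begin{equation*}
  \sigma_i\wedge\sigma_j=2q_{ij}\,\chi,\qquad Q=(q_{ij})>0,\qquad\det Q=1.
\end{equation*}
There is then a unique metric \( g \) with volume form \( \chi \) for which the \( \sigma_i \) are self-dual. Neither changes when \( \SL(3,\bR) \) acts on the triple. Using this action we can arrange \( Q=1 \), and then
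\begin{equation}
  \label{eq:normal}
  \sigma=\bigl(e_{13}+e_{42},\ e_{14}+e_{23},\ \varepsilon(e_{12}+e_{34})\bigr)
\end{equation}
in a suitable orthonormal coframe. We call \( \varepsilon=\pm1 \) the \emph{sign} of the triple. It compares \( \sigma \) with the natural orientation of \( \Lambda^+ \), so it is constant in continuous families. Norms of forms in dimension four are taken with respect to \( g \).

\begin{proposition}
  \label{prop:linear}
  Let \( \theta_1,\theta_2,\theta_3 \) be a coframe on \( \bR^3 \), and let \( \sigma_i \) be two-forms and \( \gamma \) a three-form on \( \bR^4 \). Then
  \begin{equation}
    \label{eq:phi}
    \phi=\theta_{123}-\sum_{i=1}^3\theta_i\wedge\sigma_i+\gamma
  \end{equation}
  is a \( G_2 \)-structure on \( \bR^3\oplus\bR^4 \) if and only if \( \sigma \) is definite of sign \( +1 \) and \( |\gamma|<2 \). Its volume form is then
  \begin{equation}
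    \label{eq:vol}
    \bigl(1-\tfrac14|\gamma|^2\bigr)^{1/3}\,\theta_{123}\wedge\chi.
  \end{equation}
\end{proposition}

\begin{proof}
  For \( u\in\bR^3 \) one has \( b_\phi(u)=3\,\theta_{123}\wedge(\sum u_i\sigma_i)^2 \). So \( \sigma \) must be definite if \( \phi \) is a \( G_2 \)-structure.

  Suppose \( \sigma \) is definite. Acting by \( \SL(3,\bR) \) on \( \sigma \), and dually on \( \theta \), we may assume \eqref{eq:normal}. When \( \varepsilon=1 \) and \( \gamma=0 \) we obtain the model \eqref{eq:model}, with volume form \( \theta_{123}\wedge\chi \). In general, the group \( \SU(2) \) fixing \eqref{eq:normal} is transitive on unit three-forms, so we may take \( \gamma=t\,e_{134} \) with \( t=|\gamma| \). Regrouping the terms gives
  \begin{equation*}
    \phi=-\varepsilon\,e_{12}\theta_3+e_1\omega_1+e_2\omega_2+\theta_3\omega_3,
  \end{equation*}
  where
  \begin{equation*}
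    \omega_1=\theta_1e_3+\theta_2e_4+t\,e_{34},\qquad
    \omega_2=\theta_2e_3-\theta_1e_4,\qquad
    \omega_3=\theta_{12}-\varepsilon e_{34}.
  \end{equation*}
  This again has the shape \eqref{eq:phi}, with \( (-\varepsilon e_1,e_2,\theta_3) \) in place of \( \theta \) and with no term \( \gamma \). The matrix of the products \( \tfrac12\omega_a\wedge\omega_b \) relative to \( \theta_1e_3\theta_2e_4 \) is
  \begin{equation*}
    \begin{pmatrix}1&0&-t/2\\0&1&0\\-t/2&0&\varepsilon\end{pmatrix}.
  \end{equation*}
  If \( \phi \) is a \( G_2 \)-structure, this matrix is definite by the first paragraph, so \( \varepsilon=1 \) and \( t<2 \). This proves necessity.

  Conversely, for \( \varepsilon=1 \) and \( 0\leq t<2 \) the triple of the new splitting is definite. Its sign does not depend on \( t \), and it is \( +1 \) at \( t=0 \) by the necessity just proved. The case \( \gamma=0 \) therefore applies to the new splitting. As the matrix has determinant \( 1-t^2/4 \), we get \eqref{eq:vol}.
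\end{proof}

We can now perform the reduction; compare \cite{Yao-Zhou}.

\begin{proposition}
  \label{prop:red}
  Suppose \( c\neq0 \), and choose the generators so that \( c=1 \). Then \( \phi \) has the form \eqref{eq:phi} with \( \theta_k=\alpha_k \), where \( \sigma_1,\sigma_2,\sigma_3 \) and \( \gamma \) are closed basic forms. If the action is free, then \( M=Y/T^3 \) thus carries a weakly coherent symplectic triple of sign \( +1 \) and a closed three-form \( \gamma \) with \( |\gamma|<2 \).
\end{proposition}

\begin{proof}
  Since \( \theta_k(U_l)=\delta_{kl} \), we may expand \( \phi \) as a polynomial in the \( \theta_k \) with basic coefficients. The identities \( \phi(U_i,U_j,\cdot)=\theta_k \) say that the cubic term is \( \theta_{123} \) and that there is no quadratic term. As \( d\theta_k=0 \), the equation \( d\phi=0 \) reads \( \sum\theta_i\wedge d\sigma_i+d\gamma=0 \), so \( \sigma_i \) and \( \gamma \) are closed. The remaining claims follow from Proposition~\ref{prop:linear}.
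\end{proof}

\section{Fibration via holomorphic tori}
\label{sec:fib}

In this section \( M \) is a closed smooth four-manifold homotopy equivalent to \( T^4 \), with a weakly coherent symplectic triple \( \sigma \) of sign \( +1 \). Write \( \Gamma=\pi_1(M)\cong\bZ^4 \), so that \( H_k(M;\bZ)=\Lambda^k\Gamma \). After a constant \( \SL(3,\bR) \) transformation we have
\begin{equation}
  \label{eq:V}
  \int_M\sigma_i\wedge\sigma_j=2V\delta_{ij}
\end{equation}
for some \( V>0 \). The intersection form has signature \( (3,3) \), so the \( \sigma_i \) are a basis of the self-dual harmonic forms of \( g \).

For \( u\in\bR^3 \) put \( \sigma_u=\sum u_i\sigma_i \). Each \( u\in S^2 \) determines a \( g \)-orthogonal almost complex structure \( J_u \). Its fundamental form is the self-dual form of length \( \sqrt2 \) that is pointwise orthogonal to \( \sigma_w \) for all \( w\perp u \) and pairs positively with \( \sigma_u \). The form \( \sigma_u \) tames \( J_u \), and the \( \sigma_w \) with \( w\perp u \) trivialise the bundle of anti-invariant two-forms. Thus \( c_1(J_u)=0 \), and a tangent plane is complex exactly when these \( \sigma_w \) vanish on it. By a \emph{\( J \)-curve} we mean a finite union of closed irreducible \( J \)-holomorphic curves with positive multiplicities.

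To find a first curve we need three known results on a closed four-manifold.
\begin{enumerate}
\item (Tan, Wang, Zhou and Zhu \cite{TWZZ}.) If \( J \) is tamed by a symplectic form, and the closed \( J \)-anti-invariant two-forms make up a space of dimension \( b^+-1 \), then \( J \) is compatible with a symplectic form.

\item (Li and Liu \cite{Li-Liu}.) Let \( b^+=3 \) and \( b_1=4 \), and fix a \( \Spin^c \) structure \( \mathfrak s \) whose Seiberg--Witten moduli space has expected dimension zero. Consider an \( S^2 \)-family of metrics and perturbations admitting no reducible solutions. The self-dual harmonic parts of the perturbations, measured from the reducible value, define a map \( S^2\to H^+\setminus\{0\} \); here we project to a fixed maximal positive subspace \( H^+ \) of \( H^2 \). The family Seiberg--Witten invariant depends only on the degree \( n \) of this map, and
  \begin{equation*}
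    SW_n(\mathfrak s)-SW_0(\mathfrak s)=\pm n\int_{\Pic}(c_1^2-c_2)(\ind D),
  \end{equation*}
  where \( \ind D \) is the index bundle of the Dirac operators over the torus \( \Pic \) of flat line bundles.

\item (Taubes \cite{Taubes}.) Let \( (\omega_m,J_m) \) be symplectic forms with compatible almost complex structures, converging smoothly to such a pair \( (\omega,J) \). Twist their canonical \( \Spin^c \) structure by a line bundle \( L \) with \( c_1(L)\neq0 \). Suppose the Seiberg--Witten equations with Taubes' perturbation by \( r_m\omega_m \) have solutions, where \( r_m\to\infty \). Then the Poincar\'e dual of \( c_1(L) \) is represented by a \( J \)-curve.
\end{enumerate}
The last result is stated in \cite{Taubes} for a constant sequence of pairs. Its estimates are uniform on compact families, and it is applied to families in \cite{Kronheimer,Li-Liu}. Twistor families were used to count curves on complex tori by Bryan and Leung \cite{Bryan-Leung}.

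Fix a direct summand \( \Lambda=\bZ\ell_1\oplus\bZ\ell_2 \) of \( \Gamma \), and let \( A=\ell_1\wedge\ell_2\in H_2(M;\bZ) \). This class is primitive and has \( A^2=0 \).

\begin{proposition}
  \label{prop:exist}
  For some \( u\in S^2 \) the class \( A \) is represented by a \( J_u \)-curve.
\end{proposition}

\begin{proof}
  A closed \( J_u \)-anti-invariant form is self-dual and harmonic, so it equals \( \sigma_w \) with \( w\perp u \). By (i), each \( J_u \) has a compatible symplectic form.

  These forms can be chosen smoothly in \( u \). Indeed, let \( \omega \) be compatible with \( J_{u_0} \), and let \( \kappa_u \) be its \( J_u \)-anti-invariant part. Hodge theory for \( g \) gives \( \kappa_u=d^+\xi_u+\sigma_{w(u)} \), with \( \xi_u \) and \( w(u) \) smooth in \( u \) and zero at \( u_0 \). The closed form \( \omega-d\xi_u-\sigma_{w(u)} \) is \( J_u \)-invariant, because anti-self-dual forms are. It is therefore compatible with \( J_u \) for \( u \) near \( u_0 \). A partition of unity on \( S^2 \) now gives a smooth family \( \omega_u \) of compatible symplectic forms.

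  Let \( c_1(L) \) be dual to \( A \). Since \( c_1(J_u)=0 \) and \( H^2(M;\bZ) \) is torsion-free, twisting the canonical \( \Spin^c \) structure of \( J_u \) by \( L \) gives the same \( \mathfrak s \) for all \( u \). The expected dimension is \( A^2=0 \). We have \( \omega_u\wedge\sigma_w=0 \) for \( w\perp u \), and \( \omega_u\wedge\sigma_u>0 \). So the projection of \( [\omega_u] \) to the span of the \( [\sigma_i] \) is a positive multiple of \( [\sigma_u] \). For large \( r \), Taubes' perturbations by \( r\omega_u \) thus form a family without reducibles, of degree \( n=\pm1 \).

  The degree zero chamber contains constant families. For these the moduli space is a product with \( S^2 \), and the class being integrated is pulled back from the other factor, so \( SW_0(\mathfrak s)=0 \). Choose a basis \( x_1,\dots,x_4 \) of \( H^1(M;\bZ) \) with \( c_1(L)=x_1x_2 \), and let \( y_1,\dots,y_4 \) be the dual basis of \( H^1(\Pic;\bZ) \). As \( M \) has signature zero, the index theorem for families gives
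  \begin{equation*}
    \ch(\ind D)=\int_M\exp\Bigl(x_1x_2+\sum_{i}x_iy_i\Bigr)=\pm y_3y_4\pm y_1y_2y_3y_4.
  \end{equation*}
  Hence \( c_1^2-c_2=\tfrac12c_1^2+\ch_2 \) integrates to \( \pm1 \), and \( SW_{\pm1}(\mathfrak s)\neq0 \) by (ii). For every large \( r \) there is consequently a solution at some point of \( S^2 \). Passing to a convergent sequence of such points, we apply (iii).
\end{proof}

For \( u \) as in the proposition we have \( \sigma_u(A)>0 \), and \( \sigma_w(A)=0 \) when \( w\perp u \). Rotating the triple by an element of \( \SO(3) \), which preserves \eqref{eq:V}, we may assume \( u=(0,0,1) \). We write \( J=J_u \).

\begin{proposition}
  \label{prop:fib}
  There is a smooth fibre bundle \( M\to B \) over a two-torus whose fibres are \( J \)-holomorphic tori in the class \( A \). In particular \( \sigma_1 \) and \( \sigma_2 \) vanish on the fibres. The fundamental group of each fibre maps isomorphically to \( \Lambda \), and \( \pi_1(B)=\Gamma/\Lambda \).
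\end{proposition}

\begin{proof}
  We first show that any \( J \)-curve \( \sum m_iC_i \) in the class \( A \) is an embedded torus of multiplicity one. There are no non-constant \( J \)-holomorphic spheres, since \( \pi_2(M)=0 \) and \( J \) is tamed. The adjunction inequality \cite{McDuff-Salamon} therefore gives \( C_i^2\geq2\operatorname{genus}(C_i)-2\geq0 \). The classes \( [C_i] \) lie in the annihilator of \( [\sigma_1] \) and \( [\sigma_2] \), which has signature \( (1,3) \), and they pair positively with \( [\sigma_3] \). So they lie in the closed forward cone. Their weighted sum \( A \) is null, which forces each to be a positive multiple of \( A \). As \( A \) is primitive, there is one component, of multiplicity one. Equality then holds in the adjunction inequality, and the curve is an embedded torus.

  Let \( B \) be the space of these tori. It is non-empty by Proposition~\ref{prop:exist}. It is compact in the smooth topology by Gromov's theorem \cite{Gromov}, because there are no spheres and every limit is again an embedded torus.

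  Next we deform \( C\in B \), arguing as McLean \cite{McLean} does for special Lagrangians. A nearby surface is holomorphic if and only if \( \sigma_1 \) and \( \sigma_2 \) restrict to zero on it. These restrictions always have integral zero. We thus have a smooth map from small \( C^{1,1/2} \) normal fields to pairs of \( C^{0,1/2} \) two-forms of integral zero, with derivative
  \begin{equation*}
    s\longmapsto\bigl(d\beta,\ d(T\beta)\bigr),\qquad
    \beta=(s\hook\sigma_1)|_C,\quad T\beta=(s\hook\sigma_2)|_C.
  \end{equation*}
  Every non-zero combination of \( \sigma_1 \) and \( \sigma_2 \) is non-degenerate and has \( C \) as a Lagrangian. Hence \( s\mapsto\beta \) is a bundle isomorphism onto \( T^*C \), and the endomorphism \( T \) satisfies \( \beta\wedge T\beta\neq0 \) for \( \beta\neq0 \). The scalar operator \( f\mapsto d(T\,df) \) is therefore elliptic of index zero, with only the constants in its kernel by the maximum principle. Its range consists of all two-forms of integral zero. It follows that the derivative is onto, and that \( \beta\mapsto[\beta] \) identifies its kernel with \( H^1(C;\bR) \). By the implicit function theorem and elliptic regularity, \( B \) is a smooth surface.

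  An element of the kernel solves the linearised Cauchy--Riemann equation on the normal bundle. Unless it vanishes identically, its zeros are isolated and of positive index, by the similarity principle \cite{McDuff-Salamon}. The normal bundle has degree \( A^2=0 \), so there are no zeros. Thus the evaluation map \( \{(C,x):x\in C\in B\}\to M \) is a local diffeomorphism. It is onto by compactness. It is injective because distinct curves meet positively, whereas \( A^2=0 \). This gives the fibre bundle.

  Finally, a basis of \( \pi_1(C) \) maps to two elements of \( \Gamma \) with wedge product \( \pm A \), and hence to a basis of \( \Lambda \). So \( \pi_1(B)=\Gamma/\Lambda\cong\bZ^2 \), and \( B \) is a torus.
\end{proof}

\begin{remark}
  The results (i)--(iii) serve only to show that \( B \) is non-empty. Suppose \( \sigma \) is joined to a constant triple on \( T^4 \) by a path of weakly coherent triples, as in Donaldson's deformation conjecture \cite{Donaldson:two}. Then the compactness and deformation arguments above carry the linear fibration along the path, and no gauge theory is needed.
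\end{remark}

\section{Comparison via periods}
\label{sec:comp}

We shall compare our data with their cohomology classes. If a manifold \( N \) is homotopy equivalent to a torus, then \( H^k(N;\bR)=\Lambda^kH^1(N;\bR) \). The class of a closed form \( \beta \) is thus a constant form \( \bar\beta \) on the torus \( \bar N=H_1(N;\bR)/H_1(N;\bZ) \). We begin in dimension two.

\begin{proposition}
  \label{prop:surface}
  Let \( W \) be a vector space with a quadratic form \( q \) of signature \( (2,m) \). Suppose \( \vartheta \) is a closed \( W \)-valued one-form on a two-torus \( B \), and that \( q\circ\vartheta \) is a Riemannian metric. Then \( q\circ\bar\vartheta \) is positive definite and
  \begin{equation*}
    \Area(B,q\circ\vartheta)\leq\Area(\bar B,q\circ\bar\vartheta).
  \end{equation*}
\end{proposition}

\begin{proof}
  Split \( W=W_+\oplus W_- \) orthogonally into definite subspaces, and write \( \vartheta=\vartheta_++\vartheta_- \). By compactness, \( |\vartheta_-|\leq k|\vartheta_+| \) on tangent vectors, for some \( k<1 \). Let \( f_\pm \) be primitives of \( \vartheta_\pm \) on the universal cover. The map \( f_+ \) is a local isometry for the complete metric \( |\vartheta_+|^2 \), so it is a diffeomorphism onto \( W_+ \). In particular \( \bar\vartheta_+ \) is an isomorphism. The map \( f_-\circ f_+^{-1} \) is \( k \)-Lipschitz, which gives \( |\bar\vartheta_-|\leq k|\bar\vartheta_+| \) on \( H_1(B;\bZ) \) and hence on \( H_1(B;\bR) \). This proves the first claim.

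  We may now take \( W_+ \) to be the image of \( \bar\vartheta \). Then \( q\circ\vartheta\leq|\vartheta_+|^2 \). The area of the latter metric is the covolume of the period lattice of \( \vartheta_+ \), which equals \( \Area(\bar B,q\circ\bar\vartheta) \).
\end{proof}

The fibrations of the previous section turn this into an inequality in dimension four. Note that \( \bar\sigma \) is a definite triple by \eqref{eq:V}. Its metric is flat, of total volume \( V \), and we use this metric for norms on \( \bar M \).

\begin{proposition}
  \label{prop:four}
  Let \( (M,\sigma) \) be as in section~\ref{sec:fib}, and let \( \gamma \) be a closed three-form with \( |\gamma|<2 \) everywhere. Then \( \bar\sigma \) has sign \( +1 \), we have \( |\bar\gamma|<2 \), and
  \begin{equation}
    \label{eq:four}
    \int_M\bigl(1-\tfrac14|\gamma|^2\bigr)^{1/3}\chi\leq V\bigl(1-\tfrac14|\bar\gamma|^2\bigr)^{1/3}.
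  \end{equation}
\end{proposition}

\begin{proof}
  Choose a rank two summand \( \Lambda\subset\Gamma \). Rotate \( \sigma \) and fibre \( M \) as in Proposition~\ref{prop:fib}. We orient the fibres by \( \sigma_3 \) and put \( a=\sigma_3(A)>0 \).

  At a point of \( M \), apply the Gram--Schmidt process to \( \sigma \). Since \( \det Q=1 \), we find an orthonormal coframe, a \( 2\times2 \) matrix \( P \) with \( p=\det P>0 \), and numbers \( k_1,k_2 \) such that
  \begin{equation}
    \label{eq:frame}
    \begin{gathered}
      (\sigma_1,\sigma_2)=(e_{13}+e_{42},\ e_{14}+e_{23})P,\\
      \sigma_3=p^{-1}(e_{12}+e_{34})+k_1\sigma_1+k_2\sigma_2.
    \end{gathered}
  \end{equation}
  Here \( p=(q_{11}q_{22}-q_{12}^2)^{1/2} \) is a smooth function on \( M \). As \( \SU(2) \) is transitive on complex lines, we may assume that \( e_1 \) and \( e_2 \) vanish on the fibre. From \eqref{eq:frame} we get \( \sigma_3^2\geq2p^{-2}\chi \), and so
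  \begin{equation}
    \label{eq:first}
    \int_Mp^{-2}\chi\leq V.
  \end{equation}

  Let \( C \) be a fibre and \( v\in T_CB \). We lift \( v \) to a normal field along \( C \), also denoted by \( v \). By \eqref{eq:frame}, the restrictions to \( C \) satisfy
  \begin{equation}
    \label{eq:restr}
    (v\hook\sigma_1)\wedge(v\hook\sigma_2)=p|v|^2e_{34},\qquad
    \sigma_3=p^{-1}e_{34},\qquad
    v\hook\gamma=\zeta(v)\,e_{34}.
  \end{equation}
  The last equation defines a horizontal one-form \( \zeta \), and \( |\zeta|\leq|\gamma| \). None of these restrictions changes if a vertical field is added to \( v \). The forms \( (v\hook\sigma_i)|_C \), \( i=1,2 \), are closed by Cartan's formula, since \( \sigma_1 \) and \( \sigma_2 \) vanish on every fibre.

  Identify \( H^1(C;\bR) \) with \( H=\operatorname{Hom}(\Lambda,\bR) \). On \( W=H\oplus H\oplus\bR \) consider the quadratic form
  \begin{equation*}
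    q(\xi,\eta,z)=\int_C\xi\wedge\eta-\frac{z^2}{4a},
  \end{equation*}
  which has signature \( (2,3) \). Define a \( W \)-valued one-form on \( B \) by
  \begin{equation}
    \label{eq:period}
    \vartheta(v)=\Bigl([v\hook\sigma_1],\ [v\hook\sigma_2],\ \int_Cv\hook\gamma\Bigr).
  \end{equation}
  Locally each component is the integral of a closed form over a family of cycles in the fibres, so \( \vartheta \) is closed. Along a loop in \( B \) that lifts to \( \ell\in\Gamma \), the cycles \( \ell_j \) and \( C \) sweep out the classes \( \ell\wedge\ell_j \) and \( \ell\wedge\ell_1\wedge\ell_2 \). The periods of \( \vartheta \) are thus \( \bar\sigma_i(\ell,\ell_j) \) and \( \bar\gamma(\ell,\ell_1,\ell_2) \). In other words, \( \bar\vartheta \) is given by \eqref{eq:period} applied to \( \bar\sigma \), \( \bar\gamma \) and the linear fibration \( \bar M\to\bar B \).

  Since \( a=\int_Cp^{-1}e_{34} \), the Cauchy--Schwarz inequality gives
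  \begin{equation*}
    \Bigl(\int_C\zeta(v)\,e_{34}\Bigr)^2\leq a\int_Cp\,\zeta(v)^2e_{34}.
  \end{equation*}
  Together with \eqref{eq:restr} this yields
  \begin{equation}
    \label{eq:lower}
    q(\vartheta(v))\geq\int_Cp\bigl(|v|^2-\tfrac14\zeta(v)^2\bigr)e_{34}.
  \end{equation}
  At each point of \( C \) the integrand is a positive definite form in \( v \), with area element \( p(1-\frac14|\zeta|^2)^{1/2}|e_{12}| \). So \( q\circ\vartheta \) is a Riemannian metric. The function \( \det^{1/2} \) on positive \( 2\times2 \) matrices is increasing, concave and homogeneous of degree one. Applying it to \eqref{eq:lower} and integrating over \( B \), we obtain
  \begin{equation}
    \label{eq:second}
    \int_Mp\bigl(1-\tfrac14|\gamma|^2\bigr)^{1/2}\chi\leq\Area(B,q\circ\vartheta).
  \end{equation}

  Now consider the constant forms. By \eqref{eq:V}, the triple \( \bar\sigma \) has the form \eqref{eq:normal} for some sign \( \bar\varepsilon \), with \( e_1,e_2 \) vanishing on the linear fibres. These fibres are oriented by \( \bar\varepsilon e_{34} \) and have area \( a \). Let \( \zeta_\Lambda \) be the contraction of \( \bar\gamma \) with their unit bivector. Then
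  \begin{equation*}
    q(\bar\vartheta(v))=a\bigl(\bar\varepsilon|v|^2-\tfrac14\zeta_\Lambda(v)^2\bigr).
  \end{equation*}
  Proposition~\ref{prop:surface} shows that \( \bar\varepsilon=1 \), that \( |\zeta_\Lambda|<2 \), and that
  \begin{equation}
    \label{eq:third}
    \Area(B,q\circ\vartheta)\leq V\bigl(1-\tfrac14|\zeta_\Lambda|^2\bigr)^{1/2}.
  \end{equation}

  H\"older's inequality, followed by \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third}, now gives
  \begin{equation*}
    \begin{split}
      \int_M\bigl(1-\tfrac14|\gamma|^2\bigr)^{1/3}\chi
      &\leq\Bigl(\int_Mp^{-2}\chi\Bigr)^{1/3}\Bigl(\int_Mp\bigl(1-\tfrac14|\gamma|^2\bigr)^{1/2}\chi\Bigr)^{2/3}\\
      &\leq V\bigl(1-\tfrac14|\zeta_\Lambda|^2\bigr)^{1/3}.
    \end{split}
  \end{equation*}
  The left-hand side, \( V \) and the flat metric do not depend on \( \Lambda \). The three-form \( \bar\gamma \) is decomposable, so its contraction with the unit bivector of a suitable plane has norm \( |\bar\gamma| \). Rational planes are dense, and we may therefore let \( |\zeta_\Lambda| \) tend to \( |\bar\gamma| \). This proves \eqref{eq:four}. Since its left-hand side is positive, we also get \( |\bar\gamma|<2 \).
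\end{proof}

We return to dimension seven. On \( Y=\bR^7/\bZ^7 \) the form \( \bar\phi \) is simply the constant representative of \( [\phi] \).

\begin{proposition}
  \label{prop:torus}
  Let \( \phi \) be a closed \( G_2 \)-structure on \( Y=T^7 \) preserved by an effective action of \( T^3 \). Then \( \bar\phi \) is a \( G_2 \)-structure and \( \Vol(\phi)\leq\Vol(\bar\phi) \).
\end{proposition}

\begin{proof}
  The harmonic one-forms of the metric of \( \phi \) are invariant. The Albanese map \( Y\to\bar Y \) is therefore equivariant for a homomorphism \( T^3\to\bar Y \), and it has degree \( \pm1 \). An element of prime order in the kernel of this homomorphism would permute the preimages of a generic point freely and preserve their signs, so its order would divide the degree. Hence \( T^3 \) is embedded in \( \bar Y \). Projecting along a complementary subtorus gives an equivariant map \( (t_1,t_2,t_3)\colon Y\to T^3 \). Thus \( Y\cong T^3\times M \) equivariantly, where \( M \) is aspherical with fundamental group \( \bZ^4 \).

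  Suppose first that \( c\neq0 \). Choose the generators so that \( c=1 \) and so that the triple of Proposition~\ref{prop:red} satisfies \eqref{eq:V}. All the forms in \eqref{eq:phi} are closed, whence
  \begin{equation*}
    \bar\phi=\bar\theta_1\wedge\bar\theta_2\wedge\bar\theta_3-\sum_i\bar\theta_i\wedge\bar\sigma_i+\bar\gamma.
  \end{equation*}
  The \( \bar\theta_i \) span a complement of \( H^1(M;\bR) \) in \( H^1(Y;\bR) \). By Propositions~\ref{prop:four} and~\ref{prop:linear}, the form \( \bar\phi \) is a \( G_2 \)-structure. By \eqref{eq:vol}, the volumes of \( \phi \) and \( \bar\phi \) are the two sides of \eqref{eq:four}, each multiplied by \( |\int_{T^3}\theta_{123}| \).

  If \( c=0 \), put \( \phi_\delta=\phi+\delta\,dt_1\wedge dt_2\wedge dt_3 \). For small \( \delta\neq0 \) this is a closed invariant \( G_2 \)-structure covered by the previous case. So \( b_{\bar\phi_\delta} \) is definite and \( \Vol(\bar\phi_\delta)\geq\Vol(\phi_\delta) \). The right-hand side tends to \( \Vol(\phi)>0 \) as \( \delta\to0 \), so \( \det b_{\bar\phi_\delta} \) stays away from zero. The limit \( b_{\bar\phi} \) is therefore definite, and the inequality passes to the limit.
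\end{proof}

One further manifold has to be treated. Here the three-form \( \gamma \) is exact, and the argument of \cite{Donaldson:743,Fine-Yao} applies once the cohomology classes have been identified.

\begin{proposition}
  \label{prop:K3}
  Let \( Y=T^3\times K \), where \( K \) is a K3 surface with hyperK\"ahler triple \( \omega \), and let \( \hat\phi=dy_{123}-\sum dy_i\wedge\omega_i \) be the product \( G_2 \)-structure. If \( \phi\in[\hat\phi] \) is a closed \( G_2 \)-structure preserved by some effective action of \( T^3 \), then \( \Vol(\phi)\leq\Vol(\hat\phi) \).
\end{proposition}

\begin{proof}
  Contraction of invariant forms with \( U_i \) induces an antiderivation \( \iota_i \) of \( H^*(Y;\bR) \). For \( x\in H^2(K) \) we have \( 0=\iota_i(x^3)=3x^2\,\iota_ix \). By the K\"unneth formula, \( \iota_ix=0 \) whenever \( x^2\neq0 \). Hence \( \iota_i \) vanishes on \( H^*(K) \).

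  By Proposition~\ref{prop:b1} the \( [\alpha_k] \) are a basis of \( H^1(Y) \). If \( c=0 \), then \( \iota_1 \) vanishes on all of \( H^*(Y) \), and \( U_1\hook\phi \) is exact. This contradicts \( \int_Yb_\phi(U_1)\neq0 \). So we may take \( c=1 \) and apply Proposition~\ref{prop:red}.

  As \( \iota_i[\theta_j]=\delta_{ij} \), the common kernel of the \( \iota_i \) is \( H^*(K) \). It contains \( [\sigma_i] \) and \( [\gamma] \), and in particular \( [\gamma]=0 \). Comparing K\"unneth components in \( [\phi]=[\hat\phi] \) gives \( [\theta_{123}]=[dy_{123}] \). After an \( \SL(3,\bR) \) change of generators we thus have \( [\theta_i]=[dy_i] \), and then \( [\sigma_i]=[\omega_i] \). Since \( \Tr Q\geq3 \), formula \eqref{eq:vol} gives
  \begin{equation*}
    \Vol(\phi)\leq\Bigl|\int_Y\theta_{123}\wedge\chi\Bigr|
    \leq\frac16\Bigl|\int_Y\theta_{123}\wedge\sum_i\sigma_i^2\Bigr|=\Vol(\hat\phi).\qedhere
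  \end{equation*}
\end{proof}

Putting the pieces together, we arrive at the main result.

\begin{theorem}
  \label{thm:main}
  Let \( Y \) be a closed connected seven-manifold, and let \( \phi \) be a closed \( G_2 \)-structure on \( Y \) preserved by an effective action of \( T^3 \). If \( [\phi] \) contains a torsion-free \( G_2 \)-structure \( \hat\phi \), then
  \begin{equation*}
    \Vol(\phi)\leq\Vol(\hat\phi),
  \end{equation*}
  and equality holds if and only if \( \phi \) is torsion-free.

  When \( Y=T^7 \) the hypothesis on \( [\phi] \) is automatic: a class contains a closed \( G_2 \)-structure with \( T^3 \) symmetry if and only if it contains a flat \( G_2 \)-structure.
\end{theorem}

\begin{proof}
  Proposition~\ref{prop:b1} gives \( b_1(Y)\geq3 \). By the Cheeger--Gromoll theorem and the classification of holonomy groups contained in \( G_2 \), see \cite{Joyce}, a finite cover of \( (Y,\hat\phi) \) is a flat torus or a product as in Proposition~\ref{prop:K3}. A finite cover of \( T^3 \) acts on this cover, and dividing by the kernel gives an effective three-torus action. The inequality now follows from Propositions~\ref{prop:torus} and~\ref{prop:K3}.

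  Suppose equality holds. Then \( \phi \) maximises volume among the invariant closed \( G_2 \)-structures in its class. So the first variation \( \frac13\int_Yd\beta\wedge\psi \) vanishes for each invariant two-form \( \beta \). Taking \( \beta={*d\psi} \) shows that \( d\psi=0 \). Conversely, suppose \( \phi \) is torsion-free. On the finite cover \( \hat\phi \) has a three-torus symmetry, so the inequality applies there with the two forms interchanged.

  The last statement follows from Proposition~\ref{prop:torus}, since flat structures on \( T^7 \) are translation invariant.
\end{proof}

\section{Examples}
\label{sec:ex}

Our first example explains why a pointwise concavity argument could not replace the fibration. The other two draw consequences for tri-symplectic four-manifolds and for the Laplacian flow.

\begin{example}[Serre's inequality]
  We use the circle-invariant triples of \cite[\S3]{Donaldson:743}. Let \( S=(S_{ij}) \) be a smooth positive definite symmetric matrix function on \( \bR^3/\bZ^3 \) with \( \sum\partial_i\partial_jS_{ij}=0 \). The two-form \( -\sum\partial_jS_{ij}\,{*dx_i} \) is closed and its coefficients have mean zero. It therefore equals \( d\xi \) for a one-form \( \xi \) of mean zero. On \( M=S^1\times\bR^3/\bZ^3 \) put
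  \begin{equation*}
    \sigma_i=(ds+\xi)\wedge dx_i+\sum_jS_{ij}\,{*dx_j},\qquad\gamma=f(x)\,dx_{123}.
  \end{equation*}
  This is a weakly coherent triple of sign \( +1 \), with \( \chi=(\det S)^{1/3}ds\wedge dx_{123} \) and \( |\gamma|^2=f^2/\det S \). We obtain a closed \( G_2 \)-structure on \( T^7 \) whenever \( f^2<4\det S \). Writing bars for mean values, Theorem~\ref{thm:main} says that \( \bar f^2<4\det\bar S \) and
  \begin{equation*}
    \int\bigl(\det S-\tfrac14f^2\bigr)^{1/3}dx\leq\bigl(\det\bar S-\tfrac14\bar f^2\bigr)^{1/3}.
  \end{equation*}
  Letting \( f \) increase to \( 2(\det S)^{1/2} \), we find
  \begin{equation*}
    \int(\det S)^{1/2}dx\leq(\det\bar S)^{1/2}.
  \end{equation*}
  For divergence-free \( S \) this is the three-dimensional periodic inequality of Serre \cite{Serre}, who proved it using the Monge--Amp\`ere equation. The function \( \det^{1/2} \) is not concave on positive \( 3\times3 \) matrices.
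\end{example}

\begin{example}[Hypersurfaces in tri-symplectic tori]
  Let \( \sigma \) be any weakly coherent symplectic triple on \( T^4 \). Replacing \( \sigma_3 \) by \( -\sigma_3 \) if necessary, which does not change \( g \), we may assume it has sign \( +1 \). Applying Proposition~\ref{prop:four} to multiples of a closed three-form \( \gamma \) gives
  \begin{equation*}
    \max|\gamma|\geq|\bar\gamma|.
  \end{equation*}
  So the comass norm of \( g \) on \( H^3(T^4;\bR) \) dominates that of the flat metric determined by the classes \( [\sigma_i] \). By duality \cite{Federer}, the least mass of a real three-cycle in any given homology class is at most its value for the flat metric.
\end{example}

\begin{example}[The Laplacian flow]
  The flow \( \partial_t\phi=dd^*\phi \) preserves the cohomology class and, by uniqueness of solutions \cite{Bryant-Xu}, the symmetries of the initial structure. Along it the volume has derivative \( \frac13\int|d^*\phi|^2 \). For any closed initial structure \( \phi_0 \) on \( T^7 \) with three-torus symmetry, Theorem~\ref{thm:main} therefore bounds the total torsion on the maximal interval of existence \( [0,t_{\max}) \):
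  \begin{equation*}
    \int_0^{t_{\max}}\!\int_{T^7}|d^*\phi_t|^2\vol_{\phi_t}\,dt\leq3\bigl(\Vol(\bar\phi_0)-\Vol(\phi_0)\bigr).
  \end{equation*}
  In particular, the unbounded growth of volume contemplated in \cite{Bryant} does not occur for these initial data.
\end{example}

\end{document}
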